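\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Nf}{N_{\mathrm{f}}}
\newcommand{\Pf}{P_{\mathrm{f}}}
\newcommand{\VC}{V_{\mathrm{C}}}
\newcommand{\Uc}{U_{\mathrm{c}}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
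\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
{\LARGE Effective mass of the polaron\\[2mm] and the dilute polaron gas}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract.} The effective mass of the Fr\"ohlich polaron is defined through the energy-momentum relation of a single electron. We prove that it also governs systems of arbitrarily many electrons. Let the coupling constant $\al$ be arbitrary and let the Coulomb repulsion $U$ lie anywhere above the threshold for binding. Consider $N$ polarons in a background of charge density at most $\rho$, with $\rho$ small. Up to an error $CN\rho^{2/3}$, their ground state energy equals $N$ times the energy of one polaron plus the ground state energy of $N$ Schr\"odinger particles with the effective mass and the screened repulsion $U-2\al$. The constant $C$ depends neither on $N$ nor on the background, and the statement is false below the threshold. We deduce three terms of the low density expansion of the energy in the thermodynamic limit. The third one is Wigner's zero-point energy, evaluated with the effective mass. No crystalline order is assumed.

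\section{Introduction}\label{sec1}

An electron moving through a polar crystal carries along a cloud of optical phonons. The compound object is the polaron, and the theory of doped ionic crystals rests on treating it as an ordinary particle, see \cite{AD10}. In Fr\"ohlich's model $N$ electrons are described by
\begin{equation}\label{HN}
H_N(U)=\sum_{j=1}^N\tfrac12p_j^2+\Nf+\sqrt\al\sum_{j=1}^N\int_{\R^3}\frac{\dd k}{\sqrt2\pi|k|}\big(\e^{\ii kx_j}a(k)+\e^{-\ii kx_j}a^*(k)\big)+U\VC .
\end{equation}
Here $\Nf$ is the number operator on the bosonic Fock space $\F$ over $L^2(\R^3)$, $\al>0$ is the coupling constant, and $\VC=\sum_{i<j}|x_i-x_j|^{-1}$. There is no ultraviolet cut-off. The electrons are fermions with spin $\frac12$. The phonons screen the repulsion $U$ down to
\begin{equation}
\ga=U-2\al ,
\end{equation}
which is positive for a real crystal.

For $N=1$ the Hamiltonian decomposes into fibers $H(P)$ of fixed total momentum. The bottom of the spectrum of $H(P)$ is denoted by $E(P)$, and the effective mass $m$ is defined by
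\begin{equation}\label{mass}
E(P)=E(0)+\frac{P^2}{2m}+O(|P|^4).
\end{equation}
This quantity is by now well understood. Dybalski and Spohn \cite{DS20} identified $1/m$ with the diffusion constant in the central limit theorem of Mukherjee and Varadhan \cite{MV20}, which Betz and Polzer extended to all $\al$ \cite{BP22}. In particular $m$ is finite. The minimum of $E$ at the origin is unique \cite{LMM23}, and $E$ is non-decreasing in $|P|$ \cite{P23}. It reaches the essential spectrum at a finite momentum \cite{S26}. At strong coupling $m$ obeys the Landau--Pekar formula, see \cite{B24} and the references there.

These results concern one electron in an otherwise empty crystal. The reason for caring about $m$ is a much larger claim, namely that a \emph{system} of polarons behaves like a system of particles with mass $m$ and repulsion $\ga$. To formulate it, let the crystal be doped with a static charge density $n(x)\le\rho$. This charge attracts the electrons and polarizes the lattice. After a shift of the phonon field its net effect is the potential $\ga\phi$, with $\phi=-n*|x|^{-1}$. Thus one wants to compare
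\begin{align}
E_N(\phi)&=\inf\operatorname{spec}\Big(H_N(U)+\ga\sum_j\phi(x_j)\Big),\label{EN}\\
E_N^{\eff}(\phi)&=\inf\operatorname{spec}\Big(\sum_j\frac{p_j^2}{2m}+\ga\VC+\ga\sum_j\phi(x_j)\Big).\label{Eeff}
\end{align}
The second operator contains no phonons. For a piece of matter the comparison is only useful if it is uniform in $N$.

For one electron in a slowly varying potential such a comparison was proved by Lieb and Seiringer \cite{LS14}. For several electrons the rigorous literature deals with other questions. These are stability and binding \cite{GM10,FLST11}, and the limit $\al\to\infty$ at fixed $N$ \cite{MS07,AL13}. Binding is an actual obstruction to the comparison, since at large $\al$ and small $\ga$ two polarons form a bipolaron \cite{MS07}. Frank, Lieb, Seiringer and Thomas \cite{FLST11} showed that there is a finite threshold $\Uc(\al)$ above which no number of polarons binds.

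We prove that, away from the threshold itself, binding is the only obstruction. For every $\al$, every $U>\Uc(\al)$ and all small $\rho$,
\begin{equation}\label{main}
\big|E_N(\phi)-NE(0)-E_N^{\eff}(\phi)\big|\le CN\rho^{2/3},
\end{equation}
with $C$ independent of $N$ and of the doping profile. Here $\Uc(\al)$ is the exact threshold, whose value need not be known. For a uniform background we then show that the energy per electron in the thermodynamic limit is
\begin{equation}\label{eos}
E(0)+c_1\,\ga\rho^{1/3}+c_2\sqrt{\frac{\ga\rho}{m}}+o(\rho^{1/2}),\qquad\rho\to0,
\end{equation}
where $c_1$ and $c_2$ are universal constants and $0<c_2\le\sqrt{3\pi}$. Hence \eqref{main} is accurate enough to detect the mass. The curvature of $E(P)$, or equivalently the diffusion constant of the polaron path measure, can be read off from the equation of state.

An expansion of the form \eqref{eos} was proposed by Wigner for the electron gas \cite{W38}, see also \cite{C61}, and is used for polarons in the physics literature \cite{FQ00}. These derivations assume that the electrons form a crystal, which remains unproved even classically \cite{L22}. Our argument does not need this assumption. To our knowledge the existence of $c_2$ is new even without phonons. On the other hand, we do not identify $c_1$ and $c_2$ with their conjectured lattice values. Also, the error in \eqref{main} has the order of the Fermi energy, so exchange effects are not resolved.

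The main difficulty is the long range of the interaction. The repulsion and the phonon-mediated attraction are each of order $N^{5/3}\rho^{1/3}$, the self-energy is of order $N$ and not known explicitly, and the mass appears only at order $N\rho^{1/2}$. We use that $H_N(2\al)$ has an energy density which is a square up to self-energy terms, so that the field of distant electrons can be shifted away exactly. The remaining interaction $\ga\VC$ is never expanded. In passing between polarons and Schr\"odinger particles we only displace the positions by independent isotropic random vectors, and Newton's theorem controls such displacements uniformly in $N$.

The plan is the following. Section~\ref{sec2} introduces the local energy and a short-range version of the no-binding condition, whose proof occupies the two appendices. Section~\ref{sec3} contains two lemmas on the electron gas. The estimate \eqref{main} is proved in Section~\ref{sec4} and the expansion \eqref{eos} in Section~\ref{sec5}.

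\section{Local energy and binding}\label{sec2}

We describe the phonons in position space and replace $a$ by $-a$. Let $X=(x_1,\dots,x_N)$ and $r_{ij}=|x_i-x_j|$. For a set $S$ of electrons put
\[
v(y)=\pi^{-3/2}|y|^{-2},\qquad v_j(y)=v(y-x_j),\qquad v_S=\sum_{j\in S}v_j,\qquad T_S=\sum_{j\in S}\tfrac12p_j^2 ,
\]
and let $T$ be the total kinetic energy. The interaction in \eqref{HN} becomes $-\sqrt\al\sum_j(a(v_j)+a^*(v_j))$, and $\int v_iv_j=1/r_{ij}$. With the notation $|A|^2=A^*A$ it follows that $H_N(U)=H_N^0+\ga\VC$, where
\begin{equation}\label{H0}
H_N^0=H_N(2\al)=T+\int\dd y\,\Big(\Big|a(y)-\sqrt\al\sum_jv_j(y)\Big|^2-\al\sum_jv_j(y)^2\Big).
\end{equation}
We write $H_S^0$ for the same operator built from the electrons in $S$ only.

By a \emph{state} we mean a function $\Psi\in H^1(\R^{3N};\F\otimes\K)$ with $\Nf^{1/2}\Psi\in L^2$, not necessarily normalized. The auxiliary Hilbert space $\K$ is arbitrary and contains the spins. The Hamiltonians act trivially on it, so it does not affect ground state energies. We write $|\Psi(X)|$ for the norm in $\F\otimes\K$ and $\la A\ra_\Psi$ for the quadratic form of $A$. The states constitute the form domain of $H_N(U)$, cf.\ \cite{LY58,GM10}, and those with compact support in $\{X\,|\,r_{ij}>0 \text{ for all } i<j\}$ are a form core. By Lemma~\ref{LY} the expectation of the integrand in \eqref{H0} is absolutely integrable in $X$ and $y$. We may therefore argue pointwise in $y$. Constants $C,c>0$ may depend on $\al$ and $U$, but never on $N$, $\rho$ or $\phi$.

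For $\Lambda\subset\R^3$ let $\F(\Lambda)$ be the Fock space over $L^2(\Lambda)$, so that $\F=\F(\Lambda)\otimes\F(\Lambda^c)$. The vacuum is denoted by $\Omega$. For real $f\in L^2$ put $\mathsf A(f)=a^*(f)-a(f)$ and $W(f)=\e^{\mathsf A(f)}$. The operators $\mathsf A(f)$ commute with each other. Hence, if $f$ depends differentiably on $X$,
\begin{equation}\label{Weyl}
a(y)W(f)=W(f)\big(a(y)+f(y)\big),\qquad\nabla_jW(f)=W(f)\big(\nabla_j+\mathsf A(\nabla_jf)\big).
\end{equation}

The first lemma cuts a subsystem out of a large system. A localization of phonons to half-spaces was used for two electrons in \cite{FLST11}. What matters here is that the error decays with the third power of the distance and does not grow with the number of electrons outside.

\begin{lemma}\label{cut}
Let $S\subset\{1,\dots,N\}$ and let $\Lambda\subset\R^3$ be measurable. Let $\Psi$ be a state on whose support the distances $d_j=\dist(x_j,\Lambda^c)$, $j\in S$, are bounded away from zero. Let $f\in L^2(\Lambda)$ be real and depend only on $(x_i)_{i\notin S}$, with bounded norm. Then there is a state $\Psi_S$ of the electrons in $S$, depending on $(x_i)_{i\notin S}$ as parameters, such that $|\Psi_S(X)|=|\Psi(X)|$ and
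\begin{equation}\label{cutineq}
\la H_S^0\ra_{\Psi_S}\le\Big\la T_S+\int\dd y\,\Big(\one_\Lambda\big|a-f-\sqrt\al\,v_S\big|^2-\al\sum_{j\in S}v_j^2\Big)+C\sum_{j\in S}d_j^{-3}\Big\ra_\Psi .
\end{equation}
If $\Psi$ is antisymmetric in the electrons of $S$, then so is $\Psi_S$.
\end{lemma}

\begin{proof}
Move the factor $\F(\Lambda^c)$ into the auxiliary space and replace it by a new copy, in which we take the coherent vector $\xi=W(\sqrt\al\,\one_{\Lambda^c}v_S)\Omega$. Put $\Psi_S=W(-f)\Psi\otimes\xi$. For $y\in\Lambda^c$ the operator $a(y)-\sqrt\al\,v_S(y)$ annihilates $\xi$. For $y\in\Lambda$ we use \eqref{Weyl}. This gives the integral in \eqref{cutineq}. By \eqref{Weyl}, $\nabla_j\xi$ is orthogonal to $\xi$ and
$|\nabla_j\xi|^2=\al\int_{\Lambda^c}|\nabla v_j|^2\le Cd_j^{-3}$.
Since $f$ does not depend on $x_j$ for $j\in S$, this is the only change in the kinetic energy. The construction is symmetric in the electrons of $S$.
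\end{proof}

The threshold for binding is
\begin{equation}\label{Uc}
\Uc(\al)=\inf\{U\ge2\al\;|\;H_N(U)\ge NE(0)\text{ on antisymmetric states, for all }N\}.
\end{equation}
It is finite for every $\al>0$ by \cite[Theorem 1]{FLST11}, where the inequality in \eqref{Uc} is proved for large $U$ without any symmetry restriction. For two electrons, variational calculations place the threshold at $2\al$ for small $\al$ and near $2.3\,\al$ for large $\al$, see the discussion in \cite{FLST11}.

The inequality in \eqref{Uc} uses the repulsion between all pairs. In the presence of a background we cannot afford this, because the long-range part of the repulsion is needed to compensate the background. The next proposition shows that the short-range part nearly suffices. Let
\[
Y_M=\sum_{i<j}\frac{\one(r_{ij}\le M)}{r_{ij}} .
\]

\begin{proposition}\label{short}
Let $2\al+\ga'>\Uc(\al)$. There is a constant $C$, depending only on $\al$ and $\ga'$, such that for all $N\ge1$ and $M\ge30$, on antisymmetric states,
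\begin{equation}
H_N^0+\ga'Y_M\ge N\Big(E(0)-\frac CM\Big).
\end{equation}
\end{proposition}

The proof is given in Appendix~\ref{appB}.

\section{The electron gas}\label{sec3}

In this section there are no phonons, and $m,\ga,\rho>0$ are arbitrary. The external potential is subject to
\medskip

\noindent\textbf{Condition D.} The function $\phi:\R^3\to\R$ is continuous and bounded from below, and $\Delta\phi\le4\pi\rho$ in the sense of distributions.
\medskip

This covers $\phi=-n*|x|^{-1}$ for every bounded integrable $n\le\rho$. It also covers $\phi(x)=\frac{2\pi}3\rho|x|^2$, the potential of a uniform background. We put
\[
\V(X)=\ga\VC+\ga\sum_j\phi(x_j),\qquad I_j(\PP)=\int\dd X\,\big|\nabla_j\sqrt{\PP}\big|^2 .
\]
Let $\E_N$ be the ground state energy of $T/m+\V$ without symmetry restriction. Then
\begin{equation}\label{var}
\E_N=\inf\Big\{\frac1{2m}\sum_jI_j(\PP)+\int\V\,\PP\;\Big|\;\PP\ge0,\ \int\PP=1\Big\}.
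\end{equation}
The functional $I_j$ is convex \cite[Theorem 7.8]{LL01}, homogeneous of degree one and translation invariant. So it does not increase when $\PP$ is convolved with a probability measure.

Fix a radial function $\eta$ with $\|\eta\|_2=1$ whose Fourier transform is smooth and supported in $|k|\le1/3$. For $\delta>0$ put $\eta_\delta(x)=\delta^{3/2}\eta(\delta x)$ and $\mu_\delta=|\eta_\delta|^2$. This is a radial probability density with
\begin{equation}\label{moments}
\int|t|^2\mu_\delta(t)\,\dd t\le C\delta^{-2},\qquad\int|t|^{-1}\mu_\delta(t)\,\dd t\le C\delta .
\end{equation}

\begin{lemma}\label{smear}
\begin{enumerate}
\item[(a)] Assume Condition D. Let $t_1,\dots,t_N$ be independent random vectors with rotation invariant laws. Then
\begin{equation*}
\begin{split}
\mathbb E\,\V(x_1+t_1,\dots,x_N+t_N)\le{}&\ga\sum_j\Big(\phi(x_j)+\frac{2\pi}3\rho\,\mathbb E|t_j|^2\Big)\\
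&+\ga\sum_{i<j}\min\big\{r_{ij}^{-1},\,\mathbb E|t_i|^{-1},\,\mathbb E|t_j|^{-1}\big\}.
\end{split}
\end{equation*}
\item[(b)] For every square-integrable function $u$ on $\R^3$ with values in a Hilbert space,
\[
\int\Big|\nabla\sqrt{\mu_\delta*|u|^2}\Big|^2\le\la u,\min(p^2,\delta^2)u\ra .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\phi-\frac{2\pi}3\rho|x|^2$ is superharmonic. The average of $|x+t|^{-1}$ over the directions of $t$ is $\min(|x|^{-1},|t|^{-1})$.

(b) Let $u_k=\hat\eta_\delta(p-k)u$, that is, $u_k(x)=(2\pi)^{-3/2}\int\dd t\,\eta_\delta(t)\e^{\ii kt}u(x-t)$. By Plancherel's theorem $\int\dd k\,|u_k(x)|^2=(\mu_\delta*|u|^2)(x)$. Multiplication by a plane wave does not change $|u_k|$. Hence, by convexity, the left hand side in (b) is at most $\int\dd k\,\|(p-b_k)u_k\|^2$ for any choice of $b_k\in\R^3$. Take $b_k=0$ for $|k|\le2\delta/3$ and $b_k=k$ otherwise. Then $|p-k|\le\delta/3$ implies $|p-b_k|\le\min(|p|,\delta)$, and integration over $k$ gives the claim.
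\end{proof}

As a first application, take in \eqref{var} a product of Gaussians with variance $s^2$ per coordinate, centred at an arbitrary configuration $X$. By part (a) the energy is at most $\V(X)+N\big(2\pi\ga\rho s^2+3/(8ms^2)\big)$. Optimizing over $s$ and $X$ we get
\begin{equation}\label{Gauss}
0\le\E_N-\inf\V\le N\sqrt{3\pi\ga\rho/m}.
\end{equation}

Classical ground states of jellium are known to be uniformly separated. The argument is due to Lieb, see \cite{L22,PS17}. We need a quantum version. Call a normalized function $F\in H^1(\R^{3N})$ \emph{$r$-confined} if it is supported in a product of closed balls of radius $r$. The centres of the balls are denoted by $z_1,\dots,z_N$.

\begin{lemma}\label{cells}
Assume Condition D and let $r>0$. The infimum of $\la T/m+\V\ra_F$ over $r$-confined $F$ is at most $\E_N+\pi^2N/(2mr^2)$. If $r\le\rho^{-1/3}/50$, there is an $r$-confined $F$ with
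\[
\la T/m+\V\ra_F\le\E_N+\frac{5N}{mr^2},\qquad|z_i-z_j|\ge\frac4{25}\rho^{-1/3}\quad\text{for all }i\ne j .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be the normalized Dirichlet ground state of the ball $B(0,r)$. The first claim is the IMS localization formula for the functions $\prod_j\chi(x_j-z_j)$, whose squares integrate to one over the centres.

Now let $F$ be $r$-confined with energy within $\ga\rho^{1/3}$ of the infimum, and let $i\ne j$. Translate the variable $x_i$ by a vector uniformly distributed on the sphere of radius $\rho^{-1/3}$. Each translate is $r$-confined and has the same kinetic energy. By Lemma~\ref{smear}(a) the energy changes on average by at most
\[
\ga\Big(\frac{2\pi}3\rho^{1/3}+\rho^{1/3}-\frac1{|z_i-z_j|+2r}\Big).
\]
This number is at least $-\ga\rho^{1/3}$. Since $2+2\pi/3<5$, we obtain $|z_i-z_j|+2r\ge\rho^{-1/3}/5$. As $\pi^2/2<5$, any $F$ sufficiently close to the infimum has both properties.
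\end{proof}

The balls in the second part of the lemma are disjoint, so $F$ can be antisymmetrized without changing its energy. Taking $r=\rho^{-1/3}/50$ gives
\begin{equation}\label{stat}
\E_N\le E_N^{\eff}(\phi)\le\E_N+CN\rho^{2/3}/m .
\end{equation}

\section{Many polarons in a dilute background}\label{sec4}

From now on $m$ is the effective mass and $\ga=U-2\al$. Let $\Pf$ be the momentum of the field. The unitary $\e^{\ii\Pf x}$, followed by the Fourier transform in $x$, turns the one-electron Hamiltonian $H_1^0$ into the direct integral of
\[
H(P)=\tfrac12(P-\Pf)^2+\Nf-\sqrt\al\,\big(a(v)+a^*(v)\big).
\]
We collect what is needed about a single polaron.

\begin{lemma}\label{one}{\rm\cite{DS20,P23}}
For every $\al>0$ the following holds.
\begin{enumerate}
\item For $P$ near zero, $E(P)$ is a simple isolated eigenvalue of $H(P)$. It is rotation invariant and real analytic in $P$.
\item The normalized ground state $\psi_P$, with $\la\psi_0,\psi_P\ra>0$, is a smooth function of $P$ near zero with values in the form domain of $H(0)$.
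\item $E(P)$ is non-decreasing in $|P|$, and $1<m<\infty$.
\end{enumerate}
\end{lemma}

Part 1 is contained in \cite[Lemma 4.1]{DS20}. Part 2 follows from it by perturbation theory of forms, because $H(P)=H(0)-P\cdot\Pf+\frac12P^2$ and $\Pf$ is form bounded relative to $H(0)$. Part 3 is proved in \cite{P23}. Parts 1 and 3 imply \eqref{mass} and, for all small $\delta$,
\begin{equation}\label{EP}
E(P)\ge E(0)+\frac{1-C\delta^2}{2m}\min(P^2,\delta^2),\qquad P\in\R^3 .
\end{equation}

This is our main result.

\begin{theorem}\label{thm1}
Let $\al>0$ and $U>\Uc(\al)$. There are constants $C,\rho_0>0$, depending only on $\al$ and $U$, such that
\begin{equation}\label{thm1eq}
\big|E_N(\phi)-NE(0)-E_N^{\eff}(\phi)\big|\le CN\rho^{2/3}
\end{equation}
for all $N\ge1$, all $0<\rho\le\rho_0$ and all $\phi$ satisfying Condition D.
\end{theorem}

The condition on $U$ cannot be relaxed, except possibly to include the endpoint. Indeed, take $\phi=0$ and let $\rho\to0$. For $\ga>0$ the estimate \eqref{thm1eq} then says that $E_N(0)=NE(0)$ for all $N$, which forces $U\ge\Uc(\al)$. The proof applies unchanged to bosons, or to any number of spin states, if $\Uc$ is defined accordingly.

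By \eqref{stat} we may replace $E_N^{\eff}(\phi)$ by $\E_N$. The Hamiltonian in \eqref{EN} is $H_N^0+\V$. For the lower bound we cut out each isolated electron with its cloud, and show that the remaining electrons pay more repulsion than they can gain. For the upper bound we give each electron a phonon field of its own and then merge these fields. Two auxiliary lemmas are needed for the latter step.

The first provides trial states with the correct mass, in which the electron is displaced from the centre of the polaron by an isotropic random vector. This displacement is modelled on the corrector in the martingale proof of the central limit theorem \cite{BS05}.

\begin{lemma}\label{dress}
There are a sphere $\Sigma\subset\R^3$ centred at the origin, with normalized surface measure, a finite-dimensional subspace $\F_0$ of the form domain of $H(0)$, and an isometry $\iota:L^2(\Sigma)\to\F_0\otimes L^2(\Sigma)$ with $\iota1=\psi_0\otimes1$, such that the unit vectors $\varphi_P=\iota(t\mapsto\e^{\ii Pt})$ satisfy
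\begin{equation}\label{dresseq}
\la\varphi_P,H(P)\varphi_P\ra\le E(0)+\frac{P^2}{2m}+CP^2\min(|P|,1),\qquad P\in\R^3 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi_\nu=-\ii\,\partial_\nu\psi_P|_{P=0}$ for $\nu=1,2,3$. The vector $\psi_0$ is rotation invariant and $(\xi_\nu)$ transforms as a vector. Therefore $\la\psi_0,\xi_\nu\ra=0$ and $\la\xi_\nu,\xi_{\nu'}\ra=\frac13b^2\delta_{\nu\nu'}$ for some $b\ge0$. Let $\Sigma$ have radius $b$; if $b=0$ it is a point. The functions $1,t_1,t_2,t_3\in L^2(\Sigma)$ have the same Gram matrix as $\psi_0,\xi_1,\xi_2,\xi_3$. So an isometry is defined by
\[
\iota1=\psi_0\otimes1,\qquad\iota t_\nu=\xi_\nu\otimes1,\qquad\iota h=\psi_0\otimes h\quad\text{for }h\perp1,t_1,t_2,t_3 .
\]
We let $\F_0$ be the span of $\psi_0$ and the $\xi_\nu$. Then $\iota$ is bounded as a map into the form domain. This gives \eqref{dresseq} for $P$ bounded away from zero. For small $P$ it gives $\varphi_P=\psi_P\otimes1+O(P^2)$ in the form norm. Since $H(P)\ge E(0)$, the triangle inequality yields
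\[
\big\|(H(P)-E(0))^{1/2}\varphi_P\big\|\le(E(P)-E(0))^{1/2}+CP^2,
\]
and \eqref{dresseq} follows from \eqref{mass}.
\end{proof}

The second lemma controls the dipole field of the other clouds. This field decays like $|y|^{-3}$, so it is not absolutely summable.

\begin{lemma}\label{Bessel}
Let $|z_i-z_j|\ge8r$ for $i\ne j$, $|x_j-z_j|\le2r$ and $\Lambda_j=B(z_j,3r)$. Put $h_j=\one_{\Lambda_j^c}\partial_\nu v_j$ for a fixed $\nu\in\{1,2,3\}$. Then $\sum_j|h_j\ra\la h_j|\le Cr^{-3}$ as an operator on $L^2(\R^3)$.
\end{lemma}

\begin{proof}
Let $w$ be a smooth radial function equal to $v$ for $|y|\ge1$, and let $w_r(y)=r^{-2}w(y/r)$. Then $h_j=g_j-\one_{\Lambda_j}g_j$ with $g_j=\partial_\nu w_r(\cdot-x_j)$. The functions $\one_{\Lambda_j}g_j$ have disjoint supports and squared norms at most $Cr^{-3}$. It remains to treat the $g_j$.

We have $\hat v(k)=c/|k|$, $v-w\in L^1$, and the third derivatives of $w$ are integrable. Hence $|k|(1+k^2)\hat w(k)$ is bounded. For $f\in L^2$ the function $u=\partial_\nu w_r*f$ therefore satisfies $\|u\|_2+r^2\|\Delta u\|_2\le C\|f\|_2$. Sobolev's inequality on the disjoint balls $B(x_j,r)$ gives
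\[
\sum_j|\la g_j,f\ra|^2=\sum_j|u(x_j)|^2\le Cr^{-3}\big(\|u\|_2^2+r^4\|\Delta u\|_2^2\big)\le Cr^{-3}\|f\|_2^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}, lower bound]
Choose $0<\eps<U-\Uc(\al)$ and put $\ga'=\ga-\eps$. We use the parameters
\[
\delta=\rho^{1/6},\qquad L=\lambda\rho^{-1/3},\qquad r=L/10,\qquad M=K_1L,\qquad M'=K_2M .
\]
The constants $K_1\ge2$, $K_2\ge1$ and $\lambda>0$ will be fixed in Step 3, independently of $\rho$. After that $\rho_0$ is taken so small that $M\ge30$, $r\ge1$, and \eqref{EP} applies with $C\delta^2\le1$.

\emph{Step 1: localization.} Let $\Psi$ be a normalized antisymmetric state of compact support. As in \cite{FLST11} we sort the electrons by the distance $D_j=\min_{i\ne j}r_{ij}$ to the nearest neighbour. Let $\theta$ be $0$ on $[0,L]$, $\pi/2$ on $[2L,\infty]$ and linear in between. For $J\subset\{1,\dots,N\}$ put
\[
\chi_J(X)=\prod_{j\in J}\cos\theta(D_j)\prod_{j\notin J}\sin\theta(D_j).
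\]
Then $\sum_J\chi_J^2=1$ and $\sum_J|\nabla\chi_J|^2=\sum_j|\nabla\theta(D_j)|^2\le CNL^{-2}$. With $\chi$ as in the proof of Lemma~\ref{cells} and $Z=(z_j)_{j\notin J}$, let
\[
\Phi=\Psi_{J,Z}=\chi_J\prod_{j\notin J}\chi(x_j-z_j)\,\Psi .
\]
We have $\sum_J\int\dd Z\,\|\Psi_{J,Z}\|^2=1$, and the IMS error is at most $CNL^{-2}$. It is thus enough to prove, for each nonzero $\Phi$ after normalization, that
\begin{equation}\label{goal}
\la H_N^0+\V\ra_\Phi\ge NE(0)+\E_N-CN\rho^{2/3}.
\end{equation}
The state $\Phi$ is antisymmetric in the electrons of $J$. On its support $D_j\le2L$ for $j\in J$, while $D_j\ge10r$ and $|x_j-z_j|\le r$ for $j\notin J$.

\emph{Step 2: splitting the field.} Divide the electrons into the group $J$ and the singletons $\{j\}$, $j\notin J$. To $\{j\}$ assign the ball $\Lambda_{\{j\}}=B(z_j,2r)$. These balls are disjoint. To $J$ assign the complement $\Lambda_J$ of their union. Every electron has distance at least $r$ from the regions of the other groups. Apply Lemma~\ref{cut} to each group $S$, with $\Lambda=\Lambda_S$ and $f=\sqrt\al\,\one_{\Lambda_S}v_{S^c}$. The square in \eqref{cutineq} is then the one in \eqref{H0}, restricted to $\Lambda_S$. Since the regions partition $\R^3$, summation gives
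\begin{equation}\label{split}
\la H_N^0\ra_\Phi\ge\sum_{j\notin J}\la H^0_{\{j\}}\ra_{\Phi_{\{j\}}}+\la H_J^0\ra_{\Phi_J}-CNr^{-3}.
\end{equation}
If $J$ is empty, its term is non-negative and is dropped. Otherwise Proposition~\ref{short} gives
\begin{equation}\label{bad}
\la H_J^0\ra_{\Phi_J}\ge|J|\Big(E(0)-\frac CM\Big)-\ga'\sum_{i<j,\ i,j\in J}\Big\la\frac{\one(r_{ij}\le M)}{r_{ij}}\Big\ra_\Phi .
\end{equation}

Let $\PP$ be the probability density obtained from $|\Phi|^2$ by convolution with $\mu_\delta$ in each $x_j$, $j\notin J$, and with $\mu_{1/M'}$ in each $x_j$, $j\in J$. For $j\notin J$ the function $u=\e^{\ii\Pf x_j}\Phi_{\{j\}}$ has the same pointwise norm as $\Phi$, and $\la H^0_{\{j\}}\ra_{\Phi_{\{j\}}}\ge\la u,E(p_j)u\ra$. We use \eqref{EP}, and then Lemma~\ref{smear}(b) at fixed positions of the other electrons. The convolutions in the other variables do not increase $I_j$. Hence
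\begin{equation}\label{good}
\la H^0_{\{j\}}\ra_{\Phi_{\{j\}}}\ge E(0)+\frac{1-C\delta^2}{2m}I_j(\PP),\qquad j\notin J .
\end{equation}
For $j\in J$, Lemma~\ref{smear}(b) gives $I_j(\PP)\le(M')^{-2}\le L^{-2}$.

\emph{Step 3: the potential energy.} We compare $\la\V\ra_\Phi$ with $\int\V\PP$ by Lemma~\ref{smear}(a). No pair interaction is increased by the convolutions. By \eqref{moments}, a pair with a member in $J$ has afterwards an interaction of at most $C\ga/M'$. Fix $K_2$ so that this is at most $\eps/(2M)$. If such a pair has $r_{ij}\le M$, then even after paying for the last term of \eqref{bad} we are left with a gain of at least
\[
\frac{\ga-\ga'}{r_{ij}}-\frac\eps{2M}\ge\frac\eps{2r_{ij}} .
\]
Each $j\in J$ has a neighbour within distance $2L\le M$, and each pair arises in this way at most twice. So the total gain is at least $\eps|J|/(8L)$. The external potential increases by at most $C\rho\delta^{-2}=C\rho^{2/3}$ for each $j\notin J$ and by at most $C\rho(M')^2$ for each $j\in J$. Together with \eqref{split}--\eqref{good} this gives
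\begin{align*}
\la H_N^0+\V\ra_\Phi\ge{}&NE(0)+\frac{1-C\delta^2}{2m}\sum_{j=1}^NI_j(\PP)+\int\V\PP-CN\big(\rho^{2/3}+L^{-2}\big)\\
&+\frac{|J|}L\Big(\frac\eps8-\frac C{K_1}-CK_1^2K_2^2\lambda^3\Big).
\end{align*}
We choose $K_1$ large and then $\lambda$ small, so that the last bracket is non-negative. Finally, by \eqref{var} and \eqref{Gauss},
\[
\frac{1-C\delta^2}{2m}\sum_jI_j(\PP)+\int\V\PP\ge(1-C\delta^2)\E_N+C\delta^2\inf\V\ge\E_N-C'N\rho^{5/6}.
\]
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}, upper bound]
\emph{Step 1: the effective trial function.} Let $\delta=\rho^{1/6}$ and $r=\rho^{-1/3}/50$, and take $F$ from Lemma~\ref{cells}. Then $|z_i-z_j|\ge8r$ and $\la T/m+\V\ra_F\le\E_N+CN\rho^{2/3}$. We claim that
\begin{equation}\label{mom}
\sum_j\la p_j^2\ra_F\le CN\rho^{1/2},\qquad\sum_j\big\la(p_j^2-\delta^2)_+\big\ra_F\le CN\rho^{2/3}.
\end{equation}
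The first bound follows from \eqref{Gauss}. For the second, insert $\mu_\delta^{\otimes N}*|F|^2$ into \eqref{var}. Lemma~\ref{smear} gives
\[
\E_N\le\frac1{2m}\sum_j\big\la\min(p_j^2,\delta^2)\big\ra_F+\la\V\ra_F+CN\rho^{2/3},
\]
and we compare this with the upper bound on the energy of $F$.

\emph{Step 2: one field for each electron.} Take $N$ copies of $\F$. Operators on the $j$-th copy carry a superscript $(j)$, and $H^{(j)}$ is the Hamiltonian of electron $j$ coupled to that copy. With $\iota$ from Lemma~\ref{dress}, regard $F(X+\,\cdot\,)$ as an element of $L^2(\Sigma^N)$ and define
\[
\tilde\Theta(X)=\iota^{\otimes N}F(X+\,\cdot\,),\qquad\Theta(X)=\prod_j\e^{-\ii\Pf^{(j)}x_j}\,\tilde\Theta(X).
\]
The Fourier transform of $\tilde\Theta$ is $\hat F(P_1,\dots,P_N)\,\varphi_{P_1}\otimes\dots\otimes\varphi_{P_N}$. We have $P^2\min(|P|,1)\le2\delta P^2+\frac43(P^2-\delta^2)_+$. So \eqref{dresseq} and \eqref{mom} yield
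\begin{equation}\label{priv}
\sum_j\la H^{(j)}\ra_\Theta\le NE(0)+\la T/m\ra_F+CN\rho^{2/3}.
\end{equation}
Since $\iota$ is an isometry, $|\Theta|^2$ is the convolution of $|F|^2$ with the uniform measure on $\Sigma^N$. By Lemma~\ref{smear}(a),
\begin{equation}\label{pot}
\la\V\ra_\Theta\le\la\V\ra_F+CN\rho .
\end{equation}
For small $\rho$ we have $|x_j-z_j|\le2r$ on the support of $\Theta$.

\emph{Step 3: merging the fields.} Let $\Lambda_j=B(z_j,3r)$ and let $\Lambda_0$ be the complement of the union of these disjoint balls. From the $j$-th copy of $\F$ take the factor $\F(\Lambda_j)$, and adjoin $\F(\Lambda_0)$ in its vacuum state. We identify $\F(\Lambda_0)\otimes\dots\otimes\F(\Lambda_N)$ with the physical Fock space $\F$ and put all other factors into $\K$. The trial state is
\[
\Psi=W(f)\Theta,\qquad f=\sqrt\al\sum_j\one_{\Lambda_j^c}v_j .
\]
It satisfies $|\Psi(X)|=|\Theta(X)|$. By \eqref{Weyl},
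\[
\Big(a(y)-\sqrt\al\sum_iv_i(y)\Big)\Psi=
\begin{cases}W(f)\big(a^{(j)}(y)-\sqrt\al\,v_j(y)\big)\Theta,&y\in\Lambda_j,\ j\ge1,\\0,&y\in\Lambda_0 .\end{cases}
\]
Thus, for every $y$, the integrand of \eqref{H0} in the state $\Psi$ is at most the sum of the $N$ one-electron integrands in the state $\Theta$. Moreover $\nabla_j\Psi=W(f)(\nabla_j+A_j)\Theta$ with $A_j=\sqrt\al\,\mathsf A(\one_{\Lambda_j^c}\nabla_jv_j)$. Hence
\begin{equation}\label{merge}
\la H_N^0\ra_\Psi\le\sum_j\Big(\la H^{(j)}\ra_\Theta+|\la\nabla_j\Theta,A_j\Theta\ra|+\tfrac12\|A_j\Theta\|^2\Big).
\end{equation}

\emph{Step 4: the error terms.} We have $\mathsf A(h)^*\mathsf A(h)\le4a^*(h)a(h)+2\|h\|^2$. The physical number operator is bounded by $\sum_j\Nf^{(j)}$ in the state $\Theta$, and this has expectation at most $CN$ because $\F_0$ is finite-dimensional. So Lemma~\ref{Bessel} gives
\begin{equation}\label{A2}
\sum_j\|A_j\Theta\|^2\le Cr^{-3}\big(\la\Nf\ra_\Theta+N\big)\le CN\rho .
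\end{equation}

The Schwarz inequality is too crude for the cross term, since $\|\nabla_j\Theta\|$ is of order one. We use instead that a polaron at rest carries no current. Let $\Theta_j=\e^{\ii\Pf^{(j)}x_j}\Theta$. The operator $A_j$ does not act on the $j$-th copy of $\F$, and $\|\nabla_j\Theta_j\|=\|\nabla_jF\|$. Therefore
\[
|\la\nabla_j\Theta,A_j\Theta\ra|\le\|\nabla_jF\|\,\|A_j\Theta\|+|\la G\Theta_j,A_j\Theta_j\ra| ,
\]
where $G$ is the compression of $\Pf^{(j)}$ to $\F_0$, a bounded operator. Let $\Pi=1-|\psi_0\ra\la\psi_0|$ on the $j$-th copy. By rotation invariance $\la\psi_0,\Pf\psi_0\ra=0$, so $G=\Pi G+(1-\Pi)G\Pi$. The operator $A_j$ is antisymmetric and commutes with $G$ and $\Pi$. It follows that
\[
|\la G\Theta_j,A_j\Theta_j\ra|\le C\|\Pi\Theta_j\|\,\|A_j\Theta\| .
\]
From $\|\Pi\varphi_P\|\le\|\varphi_P-\varphi_0\|\le C|P|$ we get $\|\Pi\Theta_j\|\le C\|\nabla_jF\|$. With \eqref{mom} and \eqref{A2},
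\begin{equation}\label{cross}
\sum_j|\la\nabla_j\Theta,A_j\Theta\ra|\le C\sum_j\|\nabla_jF\|\,\|A_j\Theta\|\le CN\rho^{3/4}.
\end{equation}

The bounds \eqref{priv}--\eqref{cross} show that $\la H_N^0+\V\ra_\Psi\le NE(0)+\E_N+CN\rho^{2/3}$. Expand $\Psi$ in an orthonormal basis of $\K$. At least one component obeys the same bound after normalization. Its electrons lie in disjoint balls, so it can be given spins and antisymmetrized without changing its energy.
\end{proof}

\section{The equation of state at low density}\label{sec5}

We now specialize to the uniform background, $\phi_\rho(x)=\frac{2\pi}3\rho|x|^2$. The energy per electron is measured relative to a continuous neutralizing charge. Thus we let $e_+(\rho)$ and $e_-(\rho)$ be the upper and lower limits, as $N\to\infty$, of
\[
\frac1N\Big(E_N(\phi_\rho)-\frac9{10}\Big(\frac{4\pi\rho}3\Big)^{1/3}\ga N^{5/3}\Big).
\]

\begin{theorem}\label{thm2}
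There are universal constants $c_1\in\R$ and $0<c_2\le\sqrt{3\pi}$ such that, for all $\al>0$ and $U>\Uc(\al)$,
\begin{equation}
e_\pm(\rho)=E(0)+c_1(U-2\al)\rho^{1/3}+c_2\sqrt{\frac{(U-2\al)\rho}m}+o(\rho^{1/2})\qquad\text{as }\rho\to0 .
\end{equation}
\end{theorem}

The constant $c_1$ is the ground state energy per particle of classical jellium at unit density. The upper bound on $c_2$ is the value obtained by letting each electron oscillate independently, as in \cite{W38}.

In view of Theorem~\ref{thm1} the proof concerns only the electron gas. Put
\[
V_N(X)=\frac{2\pi}3\sum_j|x_j|^2+\VC-\frac9{10}\Big(\frac{4\pi}3\Big)^{1/3}N^{5/3},\qquad\E_N(\hbar)=\inf\operatorname{spec}(\hbar^2T+V_N),
\]
without symmetry restriction. Section~\ref{sec3} applies with $\ga=\rho=1$ and $m=\hbar^{-2}$. Let $B_N$ be the closed ball of volume $N$ centred at the origin. If all particles lie in $B_N$, then $V_N$ is the electrostatic energy of the particles together with the background $-\one_{B_N}$. In general $V_N$ is not smaller than this energy. Hence $V_N\ge-CN$ by the bound of Lieb and Narnhofer \cite{LN75}.

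\begin{lemma}\label{TL}
The limit $\varepsilon(\hbar)=\lim_{N\to\infty}\E_N(\hbar)/N$ exists for all $\hbar\ge0$.
\end{lemma}

\begin{proof}
We adapt the packing argument of \cite{LL72,LN75}. By \eqref{Gauss} it suffices to consider $\hbar>0$. Constants in this proof may depend on $\hbar$. Note first that $n$ independent uniformly distributed particles in a bounded set $\Gamma$ of volume $n$, with background $-\one_\Gamma$, have non-positive mean electrostatic energy. Taking $\Gamma=B_N$ and using \eqref{Gauss}, we see that $\underline\varepsilon=\liminf\E_N(\hbar)/N$ is finite.

Fix $r>0$. By compactness there is an $r$-confined function $F$ of $n$ particles with least energy. We claim that the mean position $\bar x_j$ of each particle lies in $B_n$. If $x_j$ is translated by $w-\bar x_j$, the energy becomes, up to a constant,
\[
\Big(\frac{2\pi}3|w|^2+\one_{B_n}*|w|^{-1}\Big)+(\nu-\one_{B_n})*|w|^{-1},
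\]
where $\nu$ is a positive measure of mass $n-1$ with compact support. The first term is constant on $B_n$ and strictly larger outside. The second is lower semicontinuous, superharmonic outside $B_n$, and asymptotic to $-1/|w|$. It therefore attains its minimum in $B_n$. Since $w=\bar x_j$ minimizes the sum, the claim follows. Thus all particles stay in the ball $B_n'$ whose radius exceeds that of $B_n$ by $2r$. Averaging $|F|^2$ over rotations does not increase the functional in \eqref{var}.

Let $\eps>0$ and take $r$ large. By the first part of Lemma~\ref{cells} there are arbitrarily large $n$ with $|B_n'|\le(1+\eps)n$ and a rotation invariant $n$-particle density in $B_n'$ of energy at most $n(\underline\varepsilon+\eps)$. We can select finitely many such $n$ so that every sufficiently large ball $B_N$ is filled by disjoint translates of the $B_n'$, up to a volume $\eps N$. To see this, choose sizes of widely different orders of magnitude and insert them in decreasing order on cubic grids. Each step covers more than half of what is left.

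Put independent copies of the above densities into these balls. Let $\Gamma$ be the part of $B_N$ not covered by the corresponding translates of the $B_n$. Its volume $n'\le2\eps N$ is the number of particles still missing. Distribute them independently and uniformly in $\Gamma$. Different balls do not interact on average, by Newton's theorem. The subsystem in $\Gamma$ has zero mean charge density and non-positive mean energy. Finally convolve the last $n'$ variables with $\mu_1$. By Lemma~\ref{smear} this costs at most $Cn'$, including their kinetic energy. Hence $\limsup\E_N(\hbar)/N\le\underline\varepsilon+C\eps$.
\end{proof}

The usual derivation of the zero-point term expands around a lattice. Since the classical minimizers are unknown, we instead compare different values of $\hbar$ directly, by dilating the fluctuations around their mean. Let
\[
\beta_N(\hbar)=\frac{\E_N(\hbar)-\min V_N}{N\hbar}.
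\]

\begin{proposition}\label{zero}
There are universal constants $c,C,\hbar_0>0$ such that, for all $N$ and $0<\hbar\le\hbar'\le\hbar_0$,
\begin{enumerate}
\item[(a)] $\beta_N(\hbar')\le\beta_N(\hbar)+C(\hbar')^{1/5}$,
\item[(b)] $c\le\beta_N(\hbar)\le\sqrt{3\pi}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r=\hbar^{2/5}\le1/100$ and take $F$ from Lemma~\ref{cells}. Its energy is at most $\E_N(\hbar)+5N\hbar^{6/5}$. Let $\bar X$ be the mean of $X$ under $|F|^2$ and write $X=\bar X+u$, so that $|u_j|\le2r$ on the support of $F$. Let $\tilde V(u)$ be the second order Taylor polynomial of $V_N$ at $\bar X$, with Hessian $K$. The background potential is quadratic. The separation of the centres gives $\sum_{i\ne j}|z_i-z_j|^{-4}\le CN$, which controls the third derivatives of $\VC$. Therefore
\begin{equation}\label{Taylor}
|V_N(\bar X+u)-\tilde V(u)|\le CNr^3=CN\hbar^{6/5}\qquad\text{if }|u_j|\le3r\text{ for all }j .
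\end{equation}

(a) Let $1\le t\le2$. Dilate $F$ about $\bar X$ by the factor $\sqrt t$ and use the result as a trial function for $(t\hbar)^2T+V_N$. The kinetic energy and the expectation of $u\cdot Ku$ are both multiplied by $t$. The linear term of $\tilde V$ has expectation zero. By \eqref{Taylor},
\[
\E_N(t\hbar)-V_N(\bar X)\le t\big(\E_N(\hbar)-V_N(\bar X)\big)+CN\hbar^{6/5}.
\]
Since $t\ge1$ and $V_N(\bar X)\ge\min V_N$, the inequality remains true with $V_N(\bar X)$ replaced by $\min V_N$ on both sides. Thus $\beta_N(t\hbar)\le\beta_N(\hbar)+C\hbar^{1/5}$. Iterating and summing a geometric series gives (a).

(b) The upper bound is \eqref{Gauss}. For the lower bound let $K'$ be the matrix $K$ with its diagonal $3\times3$ blocks $K_{jj}$ removed. Let $\zeta$ be a fixed smooth radial probability density supported in $B(0,1/20)$. For $w\in\R^{3N}$ put $\mathcal P=\sum_jw_j\,\zeta(\cdot-\bar x_j)$. The terms have disjoint supports. Newton's theorem and the positivity of their self-energies give
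\begin{equation}\label{dipole}
w\cdot K'w\le\iint\dd x\,\dd y\,\frac{\operatorname{div}\mathcal P(x)\operatorname{div}\mathcal P(y)}{|x-y|}\le4\pi\|\mathcal P\|_2^2=C_0|w|^2 .
\end{equation}
Each $K_{jj}$ has trace $4\pi$, so it has a unit eigenvector $n_j$ with eigenvalue $\kappa_j\ge1$. The affine function $\tau_j(u)=\kappa_j^{-1}n_j\cdot\nabla_j\tilde V(u)$ satisfies $n_j\cdot\nabla_j\tau_j=1$. Let $\hat\tau_j$ be $\tau_j$ truncated to $[-r,r]$. Put $\vartheta=1/(1+C_0)$ and $w_j=-\vartheta\hat\tau_jn_j$. By \eqref{dipole},
\[
\tilde V(u+w)-\tilde V(u)\le\sum_j\Big(-\vartheta\kappa_j+\frac{\vartheta^2}2(\kappa_j+C_0)\Big)\hat\tau_j^2\le-\frac\vartheta2\sum_j\hat\tau_j^2 .
\]
We apply \eqref{Taylor} at $u$ and at $u+w$. On the support of $F$ this gives
\[
V_N(\bar X+u)\ge\min V_N+\frac\vartheta2\sum_j\min(\tau_j^2,r^2)-CN\hbar^{6/5}.
\]
If only $x_j$ is moved, in the direction $n_j$, then $\tau_j$ is a coordinate along that line. As $r^2\ge\hbar$, scaling shows that
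\[
-\frac{\hbar^2}2\frac{\dd^2}{\dd\tau^2}+\frac\vartheta2\min(\tau^2,r^2)\ge2c\hbar\quad\text{on }L^2(\R)
\]
for a universal $c>0$. Summing over $j$, the energy of $F$ is at least $\min V_N+2cN\hbar-CN\hbar^{6/5}$. This proves (b) for small $\hbar_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Lemma~\ref{TL}, $\beta_N(\hbar)$ converges to $\beta(\hbar)=(\varepsilon(\hbar)-\varepsilon(0))/\hbar$ as $N\to\infty$. In Proposition~\ref{zero}(a) let first $N\to\infty$, then $\hbar\to0$, and then $\hbar'\to0$. This gives $\limsup\beta\le\liminf\beta$ at zero. So $c_2=\lim_{\hbar\to0}\beta(\hbar)$ exists, and $0<c_2\le\sqrt{3\pi}$ by part (b). With $c_1=\varepsilon(0)$ we have
\[
\varepsilon(\hbar)=c_1+c_2\hbar+o(\hbar).
\]
Now measure lengths in units of $\rho^{-1/3}$. Theorem~\ref{thm1} and \eqref{stat} give
\[
e_\pm(\rho)=E(0)+\ga\rho^{1/3}\varepsilon(\hbar)+O(\rho^{2/3}),\qquad\hbar^2=\frac{\rho^{1/3}}{m\ga},
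\]
which is the claim.
\end{proof}

\appendix

\section{Bounds on the local energy}\label{appA}

The first lemma is a position space version of the commutator estimate of Lieb and Yamazaki \cite{LY58}.

\begin{lemma}\label{LY}
Let $R:\R^3\to(0,1]$ be bounded away from zero, with Lipschitz constant at most one. Let $f\in L^2(\R^3)$ be real, and put $a_f(y)=a(y)-f(y)$ and $\mathcal N(x)=\int_{B(x,R(x))}\dd y\,|a_f(y)|^2$. Then for all one-electron states $\Phi$ and $0<\eps\le1$,
\begin{equation*}
\begin{split}
\int\dd x\int_{B(x,R(x))}\dd y\;v(y-x)&\,\big|\la\Phi(x),a_f(y)\Phi(x)\ra\big|\\
&\le\eps\la\mathcal N\ra_\Phi+\frac C\eps\int\dd x\,\big(R\,|\nabla\Phi|^2+R^{-1}|\Phi|^2\big),
\end{split}
\end{equation*}
with a universal constant $C$.
\end{lemma}

\begin{proof}
By conjugation with $W(f)$ we may take $f=0$. By density and Fatou's lemma we may assume that $\Phi$ has finitely many phonons and is smooth with compact support in all variables. Let $G(x,y)=\la\Phi(x),a(y)\Phi(x)\ra$ and $\zeta=(1-|x-y|/R(x))_+$. The identity $\operatorname{div}(x/|x|^2)=|x|^{-2}$ gives
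\[
\int\dd x\,\frac{\zeta|G|}{|x-y|^2}\le\int\dd x\,\frac{|\nabla_x(\zeta G)|}{|x-y|} .
\]
For $|x-y|<R(x)$ we have $|\nabla_x\zeta|\le2/R$ and $1-\zeta=|x-y|/R$. So the left hand side in the lemma is at most
\[
C\int\dd x\int_{B(x,R)}\dd y\,\frac{|\nabla_xG|+R^{-1}|G|}{|x-y|}\le C\int\dd x\,R^{1/2}\big(\|\nabla_xG\|+R^{-1}\|G\|\big),
\]
where the norms are those of $L^2(B(x,R),\dd y)$. The standard bounds on creation and annihilation operators give $\|G\|\le|\Phi|\,|\mathcal N^{1/2}\Phi|$ and $\|\nabla_xG\|\le2|\nabla\Phi|\,|(\mathcal N+1)^{1/2}\Phi|$. The claim follows from the Schwarz inequality and $R\le1$.
\end{proof}

Write $v=s+l$ with $s=v\one_{\{|y|\le1\}}$, and define $s_j$, $l_j$, $s_S$, $l_S$ as for $v$. Put
\begin{equation}\label{dS}
\tilde a(y)=a(y)-\sqrt\al\sum_{j=1}^Nl_j(y),\qquad\mathfrak d_S(y)=\big|\tilde a(y)-\sqrt\al\,s_S(y)\big|^2-\al\sum_{j\in S}s_j(y)^2 .
\end{equation}
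We write $\mathfrak d$ if $S$ contains all electrons, and $\tilde{\mathcal N}=\int\dd y\,|\tilde a(y)|^2$. Since $v^2=s^2+l^2$,
\begin{equation}\label{H0d}
H_N^0=T+\int\dd y\,\mathfrak d(y)-N\al\|l\|_2^2 .
\end{equation}
For every $S$, the modulus of $\la\Psi(X),\mathfrak d_S(y)\Psi(X)\ra$ is bounded by
\[
\omega_\Psi(X,y)=|\tilde a(y)\Psi|^2+2\sqrt\al\sum_js_j(y)\,|\la\Psi,\tilde a(y)\Psi\ra|+\al\sum_{i\ne j}s_i(y)s_j(y)\,|\Psi|^2 ,
\]
where $\Psi$ is evaluated at $X$. The next lemma refines the stability theorem of \cite{FLST11}: any short-range repulsion controls this absolute energy density.

\begin{lemma}\label{apriori}
Let $\ga'>0$. Let $\Psi$ be a normalized state with compact support away from the collisions $x_i=x_j$, and suppose that $\la H_N^0+\ga'Y_2\ra_\Psi\le0$. Then $\iint\dd X\,\dd y\,\omega_\Psi\le CN$, where $C$ depends only on $\al$ and $\ga'$.
\end{lemma}

\begin{proof}
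Let $R_j=\min(D_j/2,r_0)$, with $r_0\le1$ to be chosen. The balls $\mathcal B_j=B(x_j,R_j)$ are disjoint. We shall use
\begin{equation}\label{ss}
\sum_{i\ne j}\int s_is_j\le2Y_2,\qquad\int_{\mathcal B_j^c}s_j^2\le\frac C{R_j}.
\end{equation}

\emph{Step 1.} For $0<\eps\le\frac12$ and $b=\sqrt\al/(1-\eps)$ we have the identity
\[
\mathfrak d=\eps|\tilde a|^2+(1-\eps)\Big(\Big|\tilde a-b\sum_js_j\Big|^2-b^2\sum_js_j^2\Big)-\frac{\al\eps}{1-\eps}\sum_{i\ne j}s_is_j .
\]
Outside the balls $\mathcal B_j$ we drop the square in the bracket. On $\mathcal B_j$ we have $l_j=0$ and $s_j=v_j$, so the square equals $|a_f-bv_j|^2$ with $f=\sum_{i\ne j}(\sqrt\al\,l_i+bs_i)$. This function does not depend on $x_j$. Since $\Psi$ vanishes near collisions, we may cut off the singularities of $f$ without changing it on $\mathcal B_j$. For the same reason we may take $R_j$ bounded away from zero. Lemma~\ref{LY}, applied at fixed positions of the other electrons, gives
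\[
\int_{\mathcal B_j}\dd y\,\big(|a_f-bv_j|^2-b^2v_j^2\big)\ge-C\big(r_0p_j^2+R_j^{-1}\big)
\]
in the state $\Psi$, with $C$ independent of $\eps$ and $r_0$. Choose $r_0$ and $\eps$ small. With \eqref{H0d} and \eqref{ss} we obtain
\begin{equation}\label{step1}
H_N^0+\ga'Y_2\ge\tfrac12T+\eps\tilde{\mathcal N}+\tfrac12\ga'Y_2-C\sum_jR_j^{-1}.
\end{equation}

\emph{Step 2.} We show that for every $\kappa>0$
\begin{equation}\label{step2}
\sum_jR_j^{-1}\le\kappa(T+Y_2)+C_\kappa N .
\end{equation}
We may assume $N\ge2$. The function $g(x)=|x|^{-1/2}\e^{-|x|}$ satisfies $(1-\Delta)g\ge g/(4|x|^2)$ away from the origin. Let $G_j=\sum_{i\ne j}g(x_j-x_i)$. The substitution $\Psi=G_j\Psi'$ shows that $p_j^2\ge-\Delta_jG_j/G_j$. Keeping only the nearest neighbour, we get
\[
p_j^2+1+G_j\ge\frac{D_j^{-5/2}\e^{-D_j}}{4G_j}+G_j\ge D_j^{-5/4}\e^{-D_j/2}.
\]
Let $n_Q$ be the number of electrons in a cube $Q$ of the unit lattice. Then $\sum_jG_j\le C(Y_2+\sum_Qn_Q^2)\le C'(Y_2+N)$. Since $5/4>1$, this implies \eqref{step2}. By \eqref{step1}, \eqref{step2} and the hypothesis,
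\begin{equation}\label{step3}
\Big\la T+\tilde{\mathcal N}+Y_2+\sum_jR_j^{-1}\Big\ra_\Psi\le CN .
\end{equation}

\emph{Step 3.} The first and last terms of $\omega_\Psi$ are controlled by \eqref{ss} and \eqref{step3}. In the middle term write $s_j=s_j\one_{\mathcal B_j}+s_j\one_{\mathcal B_j^c}$. For the first part we use Lemma~\ref{LY} with $f=\sqrt\al\sum_{i\ne j}l_i$, together with the disjointness of the balls. For the second part we use the Schwarz inequality and $\|\sum_js_j\one_{\mathcal B_j^c}\|_2^2\le C\sum_jR_j^{-1}+2Y_2$. Both parts are bounded by a multiple of the left hand side of \eqref{step3}.
\end{proof}

\section{Proof of Proposition~\ref{short}}\label{appB}

By density it suffices to consider a normalized antisymmetric state $\Psi$ with compact support away from collisions. We may assume $\la H_N^0+\ga'Y_M\ra_\Psi\le NE(0)$, since otherwise there is nothing to prove. As $\ga'>0$ and $E(0)\le0$, Lemma~\ref{apriori} applies.

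Tile $\R^3$ by cubes $Q$ of side $M/2$, translated by a vector uniformly distributed over one cube. Let $Q'$ and $Q''$ be the concentric cubes of side $M/2+2$ and $M/2+4$. Let $\mathcal L$ be the set of points within distance $2$ of a face of the tiling. A given point lies in $\mathcal L$ with probability at most $C/M$. Choose Lipschitz functions $\chi_Q$ supported in $Q'$ with $\sum_Q\chi_Q^2=1$ and $\sum_Q|\nabla\chi_Q|^2\le C\one_{\mathcal L}$.

Assign a cube $Q_j$ to each electron. Put $\Phi=\prod_j\chi_{Q_j}(x_j)\Psi$ and $S_Q=\{j\,|\,Q_j=Q\}$. The state $\Phi$ is antisymmetric within each $S_Q$. Apply Lemma~\ref{cut} to $\Phi$ with $S=S_Q$, $\Lambda=Q''$ and $f=\sqrt\al\,\one_\Lambda l_{S^c}$. Here $d_j\ge1$, so $s_j$ vanishes outside $Q''$ for $j\in S$. Hence the integral in \eqref{cutineq} equals $\int_{Q''}\mathfrak d_S-|S|\al\|l\|_2^2$. By the definition of $\Uc(\al)$, the resulting state satisfies $H_S^0+\ga'\sum_{i<j,\ i,j\in S}r_{ij}^{-1}\ge|S|E(0)$. Therefore
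\[
|S|E(0)\|\Phi\|^2\le\Big\la T_S+\int_{Q''}\dd y\,\mathfrak d_S-|S|\al\|l\|_2^2+\ga'\sum_{i<j,\ i,j\in S}r_{ij}^{-1}+C\sum_{j\in S}d_j^{-3}\Big\ra_\Phi .
\]
For empty $S$ this holds trivially. The diameter of $Q'$ is at most $M$, because $M\ge30$. We sum over $Q$ and use \eqref{H0d} to obtain
\begin{equation}\label{sumQ}
NE(0)\|\Phi\|^2\le\Big\la H_N^0+\ga'Y_M+\int\dd y\,\Big(\sum_Q\one_{Q''}\mathfrak d_{S_Q}-\mathfrak d\Big)+C\sum_jd_j^{-3}\Big\ra_\Phi .
\end{equation}

A point $y\notin\mathcal L$ lies in exactly one $Q''$, and every electron within distance one of $y$ belongs to $S_Q$. So the integrand in \eqref{sumQ} vanishes at $y$. A point $y\in\mathcal L$ lies in at most eight of the $Q''$. There the expectation of the integrand at $X$ is at most $9\prod_j\chi_{Q_j}(x_j)^2\,\omega_\Psi(X,y)$. Finally $d_j\ge\max(1,d(x_j))$, where $d(x)$ is the distance from $x$ to the faces of the tiling.

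Now sum \eqref{sumQ} over all assignments. The IMS error is at most $C\sum_j\one_{\mathcal L}(x_j)$, which can be absorbed into the last term. We get
\[
NE(0)\le\la H_N^0+\ga'Y_M\ra_\Psi+9\int\dd X\int_{\mathcal L}\dd y\,\omega_\Psi+C\sum_j\big\la\max(1,d(x_j))^{-3}\big\ra_\Psi .
\]
It remains to average over the translation of the tiling. By Lemma~\ref{apriori} the second term has mean at most $CN/M$. The same holds for the third, since the mean of $\max(1,d(x))^{-3}$ is at most $C/M$ for each $x$. \qed

\end{document}
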